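\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Gen}{\mathcal{L}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Invariant measures for planar exclusion process\\ and the Bramson--Liggett conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nearest-neighbour exclusion process on $\Z^2$, viewed as a road with infinitely many lanes: particles have a drift along the lanes and change lanes symmetrically. Without assuming any spatial symmetry, we prove that an extremal invariant measure is either \textit{(i)} a homogeneous Bernoulli measure, or \textit{(ii)} a straight shock: its translates are totally ordered by a linear form $x-ay$, and it is asymptotic to Bernoulli measures of densities $\rho$ and $1-\rho$ on the two sides. Such a shock is determined by its density, slope and position. This proves for this model the conjecture of Bramson and Liggett that every extremal invariant measure is homogeneous orthogonally to some vector. We also show that the conjecture is false in general: it fails for nearest-neighbour kernels on $\Z^d$, $d\geq7$, with drifts along two axes.
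\end{abstract}

\section{Introduction}

The simple exclusion process \cite{spi} describes random walks on a lattice whose jumps to occupied sites are suppressed. Finding all its invariant measures is one of the oldest problems about this model. For symmetric kernels it is solved by duality. For a translation invariant kernel on $\Z^d$, the invariant measures that are themselves translation invariant are the mixtures of Bernoulli measures (see \cite[Chapter VIII]{lig} for both facts). A drift can create others. On $\Z$, for an irreducible kernel with finite mean, the remaining extremal ones are the translates of at most one measure, whose density goes from $0$ to $1$ (\cite{lig76,blm}). This measure exists if the kernel has finite range and nonzero mean (\cite{bm}).

In dimension $d\geq2$, Bramson and Liggett \cite{bl} called a measure \emph{$v$-homogeneous} if its local statistics around a site $z$ depend only on $\langle z,v\rangle$. They constructed examples of product form, and proved nonexistence and uniqueness results within this class. They conjectured that there is nothing outside it:
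\begin{quote}
(BL) Every extremal invariant measure is $v$-homogeneous for some $v\neq0$.
\end{quote}
This statement would reduce the classification to a one-dimensional problem. As a step towards $\Z^2$, they proposed the ladder process, in which one coordinate is cyclic. Amir, Bahadoran, Busani and Saada \cite{abbs} proved the analogue of (BL) for it, and showed for various models with finitely many lanes that extremal invariant measures are Bernoulli measures or shocks. We know of no irreducible kernel with a drift on $\Z^d$, $d\geq2$, for which (BL) had been proved or disproved.

In this paper we do both. We first consider the standard asymmetric exclusion process on $\Z^2$, with a drift along one axis, whose equilibrium fluctuations are studied in \cite{yau,mou}. We prove (BL) for it in a stronger form (Theorem \ref{thm:main}): an extremal invariant measure is a Bernoulli measure or a \emph{straight shock} between densities $\rho<1/2$ and $1-\rho$. Thus there are no curved interfaces, wedges, steps or local defects. We then show that a shock is determined by three real numbers (Theorem \ref{thm:unique}). Finally, we show that (BL) is false for nearest-neighbour kernels with two driven axes in dimension $d\geq7$ (Theorem \ref{thm:counter}). We do not determine which densities and slopes of planar shocks actually occur; see Remark \ref{rk:open}.

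With finitely many lanes, one compares an invariant measure with its translate by counting discrepancies \cite{blm,abbs}. Only $o(T)$ of them can reach the origin by time $T$, so they cannot annihilate there at a positive rate. The difficulty in the plane is that the relevant region has $T^{3/2}$ sites. One therefore needs a coupling whose discrepancy density is $o(T^{-1/2})$. We obtain the density $O(T^{-1/2})$ from entropy production, by writing a translation as a product of exchanges. The missing factor comes from a Liouville theorem for the scaling limit of the stationary process.

Several tools are borrowed. The entropy bound is a version of the method of Holley and Stroock \cite{hs}, with weights in the manner of Fritz \cite{fri}. Entropy inequalities are derived from coupling as in Rezakhanlou \cite{rez}. The limiting equation is of the type studied in \cite{evz}, and we use its kinetic form \cite{lpt}. Compactness follows Tartar's argument \cite{tar}, written with an interaction functional in the manner of Varadhan (see \cite{gp}). The ordering of translates is analogous to the Birkhoff property of minimal laminations \cite{ban}.

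The paper is organized as follows. Section \ref{sec:models} contains the models and results. Section \ref{sec:proofs} explains the scheme of proof and derives Theorems \ref{thm:main} and \ref{thm:unique} from four propositions, which are established in Section \ref{sec:inter}. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}.

\section{Models and results}\label{sec:models}

\subsection{Simple exclusion process}

Let $p:\Z^d\to[0,\infty)$ have finite support. The simple exclusion process (SEP) with kernel $p$ is the Feller process on $\{0,1\}^{\Z^d}$ with generator
\[
\Gen F(\eta)=\sum_{z,z'}p(z'-z)\,\eta(z)(1-\eta(z'))\,[F(\eta^{z,z'})-F(\eta)],
\]
where $\eta^{z,z'}$ is $\eta$ with the values at $z$ and $z'$ exchanged. Its semigroup is $(S_t)$. The set of invariant probability measures is $\I$, and $\I_e$ is the set of its extreme points. The Bernoulli product measure $\nu_\rho$ of density $\rho\in[0,1]$ belongs to $\I$.

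We set $\tau_z\eta=\eta(z+\cdot)$, and let $\tau_z\mu$ be the image of $\mu$ by $\tau_z$. We write $\mu(F)$ for the integral of $F$, and $\rho_\mu(z)=\mu(\eta(z))$. Configurations are compared sitewise and measures stochastically. Two of them are \emph{ordered} if one is below the other.

\begin{definition}[\cite{bl}]
Let $v\in\R^d\setminus\{0\}$. A measure $\mu$ is $v$-homogeneous if for every finite $A\subset\Z^d$ there is a continuous function $f_A$ on $\R$ such that $\mu(\eta\equiv1\mbox{ on }z+A)=f_A(\langle z,v\rangle)$ for all $z\in\Z^d$.
\end{definition}

\subsection{Invariant measures for planar multilane SEP}

Let $d=2$. We write $z=(x,y)$ and call $\Z\times\{y\}$ a \emph{lane}. The kernel is
\be\label{kernel}
p(e_1)=1+l,\qquad p(-e_1)=l,\qquad p(e_2)=p(-e_2)=r,\qquad l\geq0,\ r>0,
\ee
and $p=0$ elsewhere. Up to a time change and a lattice symmetry, this covers all nearest-neighbour kernels on $\Z^2$ with connected lanes and a nonzero drift along an axis. For $a\in\R$, let $w_a(x,y)=x-ay$.

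\begin{definition}\label{def:shock}
Let $\rho\in[0,1/2)$ and $a\in\R$. A measure $\mu$ is a $(\rho,a)$-shock measure if:
\begin{itemize}
\item[(i)] $\tau_z\mu\leq\tau_{z'}\mu$ whenever $w_a(z)\leq w_a(z')$;
\item[(ii)] $\tau_z\mu\to\nu_\rho$ as $w_a(z)\to-\infty$, and $\tau_z\mu\to\nu_{1-\rho}$ as $w_a(z)\to+\infty$;
\item[(iii)] $\sum_{x\in\Z}[\rho_\mu((x,y)+z)-\rho_\mu(x,y)]=(1-2\rho)\,w_a(z)$ for all $y\in\Z$, $z\in\Z^2$.
\end{itemize}
The set of such measures in $\I_e$ is denoted by $\I_{\rho,a}$.
\end{definition}

By \textit{(i)}, \textit{(iii)} and an ordered coupling, a shock measure satisfies
\be\label{lipschitz}
\big|\mu(\eta\equiv1\mbox{ on }z+A)-\mu(\eta\equiv1\mbox{ on }z'+A)\big|\leq|A|\,|w_a(z-z')|.
\ee
It is therefore $v$-homogeneous with $v=(1,-a)$.

\begin{theorem}\label{thm:main}
For the kernel \eqref{kernel},
\[
\I_e\subset\{\nu_\rho:\rho\in[0,1]\}\ \cup\bigcup_{\rho\in[0,1/2),\ a\in\R}\I_{\rho,a}.
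\]
In particular, (BL) holds.
\end{theorem}

\begin{theorem}\label{thm:unique}
Any two measures $\mu,\mu'\in\I_{\rho,a}$ are ordered. The sum
\be\label{displacement}
\mathsf d(\mu,\mu')=\sum_{x\in\Z}[\rho_{\mu'}(x,y)-\rho_\mu(x,y)]
\ee
is finite and does not depend on $y$. For given $\mu$, the map $\mu'\mapsto\mathsf d(\mu,\mu')$ from $\I_{\rho,a}$ to $\R$ is injective.
\end{theorem}

\subsection{Higher dimensions}

Consider the irreducible nearest-neighbour kernel on $\Z^d$ given by
\be\label{kernel_d}
p(e_i)=p_i>p(-e_i)=q_i>0\quad(i=1,2),\qquad p(\pm e_i)=r>0\quad(3\leq i\leq d).
\ee

\begin{theorem}\label{thm:counter}
For every $d\geq7$ and every kernel \eqref{kernel_d}, there is a measure in $\I_e$ that is not $v$-homogeneous for any $v\neq0$.
\end{theorem}

\begin{remark}\label{rk:open}
The following questions are not settled here.
\begin{enumerate}
\item For which $(\rho,a)$ is $\I_{\rho,a}$ nonempty? When $l>0$, the product measures of \cite[Theorem 2]{bl} are invariant $(0,0)$-shock measures. We expect that $\I_{\rho,a}$ is nonempty exactly when $\rho=0$.
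\item Does (BL) hold for all finite range kernels on $\Z^2$, and what is the smallest dimension in which it fails?
\end{enumerate}
\end{remark}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:unique}}\label{sec:proofs}

In Sections \ref{sec:proofs} and \ref{sec:inter} the kernel is \eqref{kernel}. Constants $C$ may change from line to line. For real $N\geq1$, let
\[
Q_N=\{(x,y)\in\Z^2:|x|\leq N^2,\ |y|\leq N\},\qquad\phi_N(x,y)=e^{-|x|/N^2-|y|/N}.
\]
A \emph{bond} is a pair of neighbouring sites, and $\phi_N(b)$ is the larger value of $\phi_N$ on the bond $b$.

\subsection{Main ideas}

\textbf{Step one: the cost of an exchange.} A quantity $D_b$ measures how far $\mu\in\I$ is from being invariant under the exchange across $b$. An entropy balance bounds the sum of $D_b$ over $Q_N$ by $O(N)$. Hence the sum of $\sqrt{D_b}$ is $O(N^2)$.

\medskip\noindent
\textbf{Step two: the large scale picture.} On the scale $t\sim N^2$, $x\sim N^2$, $y\sim N$, the density solves Burgers' equation with viscosity in $y$ only. Choosing $N$ at random makes the law of the limit scale invariant. We show that the limit is then constant on each side of $\{x=0\}$.

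\medskip\noindent
\textbf{Step three: improving the bound.} Where the limit is constant, the entropy fluxes cancel. So the entropy production concentrates in a thin strip, and the sum of $\sqrt{D_b}$ is $o(N^2)$.

\medskip\noindent
\textbf{Step four: ordering the translates.} This sum bounds the number of discrepancies in a coupling of $\mu$ with a translate. Over a time $N^2$, so few discrepancies cannot annihilate at a positive rate. Hence the two measures are ordered.

\medskip\noindent
\textbf{Step five: identifying the shock.} A translation invariant total order on $\Z^2$ singles out a slope, and conservation of particles gives the remaining properties.

\subsection{Coupling, attractiveness and discrepancies}

We use the basic coupling $(\eta_t,\xi_t)$, in which two processes follow the same Poisson clocks. Its generator is $\widetilde\Gen$, and it preserves order. Two measures $\mu,\mu'\in\I$ have an invariant coupling, which can be chosen supported on $\{\eta\leq\xi\}$ if $\mu\leq\mu'$ \cite[Section VIII.2]{lig}. By the Feller property, weak limits of invariant measures are invariant. So are weak limits of time averages over intervals of diverging length, even from varying initial laws.

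Write $s^\pm=\max(\pm s,0)$, and let $g^\pm(z)=(\eta(z)-\xi(z))^\pm$ indicate the two types of discrepancies. Let $\Delta F(z)=F(z+e_2)+F(z-e_2)-2F(z)$. A direct computation gives
\be\label{balance}
\widetilde\Gen g^\pm(z)=j^\pm(z-e_1)-j^\pm(z)+r\Delta g^\pm(z)-\kappa^\pm(z),
\ee
where, with $z'=z+e_1$,
\[
j^\pm(z)=g^\pm(z)\big(1-(\eta\vee\xi)(z')\big)-(\eta\wedge\xi)(z)\,g^\pm(z')+l\,[g^\pm(z)-g^\pm(z')].
\]
The annihilation term is
\[
\kappa^\pm(z)=g^\pm(z)[g^\mp(z-e_1)+g^\mp(z+e_1)]+\sum_{z'\sim z}s_{z,z'}\,[g^+(z)g^-(z')+g^-(z)g^+(z')],
\]
with $s_{z,z'}=l$ on horizontal bonds and $s_{z,z'}=r$ on vertical ones. Note that $|j^\pm(z)|\leq C[g^\pm(z)+g^\pm(z+e_1)]$. If $\eta\geq\xi$, then $j^-=0$, and $j^+$ is the difference of the currents of $\eta$ and $\xi$. The current has mean $\rho(1-\rho)$ under $\nu_\rho$.

\begin{lemma}\label{lem:order}
Let $\lambda$ be invariant for the coupled process.

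(i) If $\lambda(\kappa^+(z))=0$ for all $z$, then $\lambda$ is supported on ordered pairs. This is the case if $\lambda$ is translation invariant.

(ii) If $\lambda$ is supported on ordered pairs and its marginals are in $\I_e$, then these marginals are ordered.

(iii) If $\mu\leq\mu'$ are in $\I$ and the sum \eqref{displacement} is finite for all $y$, then it does not depend on $y$. It vanishes only if $\mu=\mu'$.
\end{lemma}

\begin{proof}
\textit{(i)} This is the argument of \cite{lig76}. Almost surely no bond carries opposite discrepancies. Of any two sites, one is joined to the other by a path of allowed jumps. So from an unordered pair, finitely many clock rings bring opposite discrepancies onto a bond, and by invariance unordered pairs have measure zero. The last claim follows from \eqref{balance}.

\textit{(ii)} One of the absorbing sets $\{\eta\leq\xi\}$, $\{\eta\geq\xi\}$ has positive measure. Conditioning on it gives an invariant measure, which has the same marginals by extremality.

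\textit{(iii)} Integrate \eqref{balance} against an ordered invariant coupling and sum over $x$. The sum \eqref{displacement} is then a nonnegative harmonic function of $y\in\Z$, hence a constant. If it vanishes, the coupling has no discrepancy.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The four propositions below are proved in Section \ref{sec:inter}. Fix $\mu\in\I$.

\medskip\noindent
\textit{Step one.} For a bond $b$, let $\pi=(\pi_{00},\pi_{01},\pi_{10},\pi_{11})$ be the conditional law under $\mu$ of the occupations on $b$, given \emph{all} other sites. Set
\[
D_b=\mu\big[(\sqrt{\pi_{10}}-\sqrt{\pi_{01}})^2\big].
\]
Let $\mu^b$ be the image of $\mu$ by the exchange across $b$, and let $\|\cdot\|$ be the total variation distance. Then
\be\label{hellinger}
\int\big(\sqrt{d\mu}-\sqrt{d\mu^b}\big)^2=2D_b,\qquad\|\mu-\mu^b\|=\mu|\pi_{10}-\pi_{01}|\leq\sqrt{2D_b}.
\ee

\begin{proposition}\label{prop:entropy}
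There is $C=C(l,r)$ such that $\sum_{b\subset Q_N}D_b\leq CN$ for all $N\geq1$.
\end{proposition}

\noindent
\textit{Step two.} For a field $F$ on $\Z^2$, let $\bar F_\ell(z)=\ell^{-1}\sum_{i=1}^\ell F(z+ie_2)$. Let $(\eta_t)_{t\in\R}$ be the stationary process with marginal $\mu$. For $n\geq1$, let $N$ be independent of it, with $\log N$ uniform on $[n,2n]$. Given integers $\ell_n$, set
\[
u_n(t,x,y)=\overline{(\eta_{N^2t})}_{\ell_n}\big(\lfloor N^2x\rfloor,\lfloor Ny\rfloor\big),\qquad(t,x,y)\in\R^3.
\]

\begin{proposition}\label{prop:limit}
One can choose $\ell_n\to\infty$, $\ell_n\leq n$, so that $(u_n)$ is tight in $L^1_{\rm loc}(\R^3)$ and every limit in law $u$ has the following properties almost surely.

(i) For all $k\in[0,1]$, in the sense of distributions,
\be\label{kruzhkov}
\partial_t(u-k)^\pm+\partial_x\big[(1-k-u)(u-k)^\pm\big]\leq r\,\partial_y^2(u-k)^\pm.
\ee

(ii) The function $u$ is constant on each of the sets $\{x<0\}$ and $\{x>0\}$.
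\end{proposition}

\noindent
Taking $k=0$ and $k=1$ in \eqref{kruzhkov} gives $\partial_tu+\partial_x[u(1-u)]=r\,\partial_y^2u$.

\medskip\noindent
\textit{Step three.}
\begin{proposition}\label{prop:gain}
We have $\displaystyle\liminf_{N\to\infty}N^{-2}\sum_b\phi_N(b)\sqrt{D_b}=0$.
\end{proposition}

\noindent
\textit{Step four.}
\begin{proposition}\label{prop:birkhoff}
If $\mu\in\I_e$, then any two translates of $\mu$ are ordered.
\end{proposition}

\noindent
\textit{Step five.}
\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{(a)} Suppose $\mu\in\I$ and $\tau_{e_1}\mu=\mu$. Then $D_b$ is invariant under horizontal translations, so Proposition \ref{prop:entropy} gives $D_b=0$ for all $b$. Thus $\mu$ is exchangeable, and by de Finetti's theorem it is a mixture of Bernoulli measures. If it is extremal, it is one of them.

\textit{(b)} From now on, let $\mu\in\I_e$ and $\tau_{e_1}\mu\neq\mu$. By Proposition \ref{prop:birkhoff}, the sequence $(\tau_{xe_1}\mu)_{x\in\Z}$ is monotone. By \textit{(a)}, its limits $\mu^\pm$ as $x\to\pm\infty$ are mixtures of Bernoulli measures. We show that they are Bernoulli measures, following an argument of \cite{abbs}.

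Take an ordered invariant coupling of $\mu$ with the larger limit. The empirical density $\mathfrak m$ of the second configuration is conserved. If $\{\mathfrak m\leq k\}$ has positive probability, conditioning on it leaves the first marginal unchanged by extremality, so $\sup_z\rho_\mu(z)\leq k$. Hence $\mathfrak m\geq\sup_z\rho_\mu(z)$ almost surely. Since this supremum is the mean of $\mathfrak m$, the variable $\mathfrak m$ is constant. The smaller limit is treated in the same way. So $\mu^\pm=\nu_{\rho^\pm}$. We have $\rho^-\neq\rho^+$, because $\mu$ lies between these measures and is not translation invariant.

\textit{(c)} Suppose $\mu'$ lies between $\nu_{\rho^-}$ and $\nu_{\rho^+}$, differs from both, and is ordered with every $\tau_{xe_1}\mu$. It cannot lie above all these translates, nor below all of them. Hence it lies between two of them, and by telescoping the sum \eqref{displacement} converges absolutely.

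This applies to $\mu'=\tau_z\mu$. By Lemma \ref{lem:order}\textit{(iii)}, $\mathsf d(\mu,\tau_z\mu)$ does not depend on the lane, so it is additive in $z$. It equals $\rho^+-\rho^-$ at $z=e_1$. Therefore, for some $a\in\R$,
\[
\mathsf d(\mu,\tau_z\mu)=(\rho^+-\rho^-)\,w_a(z).
\]
The sign of this number gives the order between $\mu$ and $\tau_z\mu$. So $\tau_z\mu$ is a monotone function of $w_a(z)$, and it tends to $\nu_{\rho^\pm}$ as $w_a(z)\to\pm\infty$.

\textit{(d)} Let $u$ be a limit in Proposition \ref{prop:limit}. It takes values between $\rho^-$ and $\rho^+$, because $\mu$ lies between $\nu_{\rho^-}$ and $\nu_{\rho^+}$. By \textit{(c)}, its mean is $\rho^\pm$ on $\{\pm x>0\}$. Hence $u=\rho^\pm$ there. The equation for $u$ gives $\rho^-(1-\rho^-)=\rho^+(1-\rho^+)$, that is, $\rho^+=1-\rho^-$. Inequality \eqref{kruzhkov} with $k=1/2$ gives $(\rho^+-\frac12)^+\geq(\rho^--\frac12)^+$, so $\rho^-<1/2$. Thus $\mu\in\I_{\rho^-,a}$.
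\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

Let $\lambda$ be an invariant coupling of $\mu,\mu'\in\I_{\rho,a}$, and let
\[
P_R^\pm=\{z:R/2\leq\pm w_a(z)\leq3R,\ |y|\leq3R\}.
\]
As $R\to\infty$, any limit point of the average of $\tau_z\lambda$ over $P_R^\pm$ is invariant and translation invariant, and its two marginals are the same Bernoulli measure. It is supported on ordered pairs by Lemma \ref{lem:order}\textit{(i)}, hence on equal pairs by the law of large numbers. So the expected number of discrepancies in $P_R^\pm$ is $o(R^2)$.

Let $\varphi\geq0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Multiply \eqref{balance} by $\varphi(w_a(z)/R)\varphi(y/R)$, integrate against $\lambda$ and sum by parts. This gives
\[
\sum_{|w_a(z)|\leq R,\ |y|\leq R}\lambda(\kappa^+(z))\leq C+\frac CR\sum_{z\in P_R^-\cup P_R^+}\lambda(g^+(z))=o(R).
\]
Averaging over lanes, we find sites $z_R$ with $w_a(z_R)\in[0,1)$ such that $\lambda(\kappa^+(z_R+z))\to0$ for every $z$. Along a subsequence, $w_a(z_R)$ converges and $\tau_{z_R}\lambda$ tends to some $\lambda'$. By Lemma \ref{lem:order}\textit{(i)}, $\lambda'$ is supported on ordered pairs.

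By \eqref{lipschitz}, the marginals of $\tau_{-z_R}\lambda'$ converge to $\mu$ and $\mu'$ along the same subsequence. A limit point is thus an invariant coupling of $\mu$ and $\mu'$ supported on the closed set of ordered pairs. By Lemma \ref{lem:order}\textit{(ii)}, $\mu$ and $\mu'$ are ordered.

The same holds with $\mu$ replaced by any translate, so part \textit{(c)} above shows that \eqref{displacement} is finite. Lemma \ref{lem:order}\textit{(iii)} gives the other claims. \qed

\section{Proofs of intermediate results}\label{sec:inter}

\subsection{Proof of Proposition \ref{prop:entropy}}

For a finite set $B$, let $H_B(\mu)$ be the conditional Shannon entropy of $\eta_B$ given $\eta_{B^c}$. It is concave in $\mu$. Moreover,
\be\label{continuity}
|H_B(\mu)-H_B(\mu')|\leq C_B\,\varepsilon\log(e/\varepsilon),\qquad\varepsilon=\|\mu-\mu'\|.
\ee
To see this, use the densities of both measures with respect to the sum of their marginals on $B^c$, and apply Jensen's inequality to the modulus of continuity of $s\log s$.

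Write $\Gen=\sum_b\Gen_b$, where $\Gen_b$ contains the jumps across $b$. The operator $1+\theta\Gen_b$ is a Markov kernel for $0\leq\theta\leq1/(1+l)$ if $b$ is horizontal, and for $0\leq\theta\leq1/r$ if $b$ is vertical. By concavity, the quotient
\[
\theta^{-1}\big[H_B(\mu(1+\theta\Gen_b))-H_B(\mu)\big]
\]
increases as $\theta\downarrow0$ to a limit $H_b'\in(-\infty,+\infty]$.

\begin{lemma}\label{lem:balance}
We have $\sum_{b\cap B\neq\emptyset}H_b'\leq0$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of bonds meeting $B$, and let $S_t^{\rm out}$ be the semigroup of the other bonds. Outside an event of probability $O(\delta^2)$, at most one clock of $\mathcal B$ rings during $[0,\delta]$, and if one does, no adjacent bond rings. That ring can then be moved to time $0$. So $\mu=\mu S_\delta$ is within total variation distance $O(\delta^2)$ of $\mu_\delta S_\delta^{\rm out}$, where $\mu_\delta=\mu(1+\delta\sum_{b\in\mathcal B}\Gen_b)$.

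The kernel $S_\delta^{\rm out}$ acts only on the conditioning variable, so it does not decrease $H_B$. By \eqref{continuity} and concavity,
\[
H_B(\mu)+o(\delta)\geq H_B(\mu_\delta)\geq\frac1{|\mathcal B|}\sum_{b\in\mathcal B}H_B\big(\mu(1+|\mathcal B|\delta\Gen_b)\big).
\]
Subtract $H_B(\mu)$, divide by $\delta$, and let $\delta\downarrow0$.
\end{proof}

Let $\pi$ be a law on the two sites of a horizontal bond $b$. Let $h^-(\pi)$ be the conditional entropy of the right site given the left one, and $h^+(\pi)$ that of the left site given the right one. For $0<\theta\leq1/(1+l)$, define the continuous functions
\[
\psi_\theta^\pm(\pi)=\theta^{-1}\big[h^\pm(\pi(1+\theta\Gen_b))-h^\pm(\pi)\big].
\]
Let $H(s)$ be the entropy of a Bernoulli variable of mean $s$. We also write $\nu_s$ for the product law on two sites. Starting from $\nu_s$, the joint entropy has derivative zero at $\theta=0$, and the two site densities have derivatives $\mp s(1-s)$. So $\psi_\theta^\pm(\nu_s)\uparrow\mp s(1-s)H'(s)$ for $0<s<1$, while $\psi^\pm_\theta(\nu_s)=0$ for $s\in\{0,1\}$. Hence
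\be\label{cancel}
\psi_\theta^-(\nu_s)+\psi_\theta^+(\nu_s)\uparrow0\quad\mbox{as }\theta\downarrow0,\qquad s\in[0,1].
\ee

Fix integers $x_1<x_2$, and let $B_m=[x_1,x_2]\times[-m,m]$. For $|y|\leq m$, let $b^-$ and $b^+$ be the bonds of lane $y$ that leave $B_m$ on the left and on the right. Let $\pi_m^\pm(y)$ be the conditional law of the occupations on $b^\pm$, given the sites outside $B_m\cup b^\pm$. Set
\[
T_m=\sum_{|y|\leq m}\Big\{\rho_\mu(x_2,y)-\rho_\mu(x_1,y)-\mu\big[\psi_\theta^-(\pi_m^-(y))+\psi_\theta^+(\pi_m^+(y))\big]\Big\}.
\]

\begin{lemma}\label{lem:box}
There are $c_0,C>0$, depending only on $l$ and $r$, such that for all integers $M\geq1$,
\[
c_0\sum_{b\subset B_M}D_b\leq\frac1M\sum_{m\geq0}e^{-m/M}T_m+C\,\frac{x_2-x_1+1}M.
\]
\end{lemma}

\begin{proof}
We bound the terms of Lemma \ref{lem:balance} for $B=B_m$.

\textit{Interior bonds.} Let $b=\{z,z'\}\subset B$, with rate $\alpha$ from $z$ to $z'$ and $\alpha'$ from $z'$ to $z$. By the chain rule, $\Gen_b$ only changes the entropy of the conditional law $\pi$ that defines $D_b$. Using $s\log(s/s')\geq(\sqrt s-\sqrt{s'})^2+s-s'$, we get
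\[
H_b'=\mu\Big[\alpha\pi_{10}\log\frac{\pi_{10}}{\pi_{01}}+\alpha'\pi_{01}\log\frac{\pi_{01}}{\pi_{10}}\Big]\geq(\alpha+\alpha')D_b+(\alpha-\alpha')[\rho_\mu(z)-\rho_\mu(z')].
\]
The last term vanishes on vertical bonds and telescopes along lanes.

\textit{Boundary bonds.} Let $b=\{z,z'\}$ with $z\in B$ and $z'\notin B$. Let $\omega$ be the configuration outside $B\cup b$. In terms of conditional entropies,
\[
H_B=H(\eta(z)\mid\eta(z'),\omega)+H(\eta_{B\setminus z}\mid\eta_b,\omega).
\]
A Markov kernel acting on $\eta_b$ does not decrease the second term. For $b=b^\pm$, this gives $H_b'\geq\mu[\psi_\theta^\pm(\pi_m^\pm(y))]$.

For a vertical bond, take $\theta=1/r$, which performs the exchange. We get $H_b'\geq r\,\mu[H(s')-H(s)]$, where $s$ and $s'$ are the conditional means of $\eta(z)$ and $\eta(z')$ given $\omega$. Now
\[
|H(s')-H(s)|\leq C\big(|\sqrt{s'}-\sqrt s|+|\sqrt{1-s'}-\sqrt{1-s}|\big).
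\]
The Hellinger distance decreases under projection on $(\omega,\eta(z))$. So \eqref{hellinger} gives $H_b'\geq-C\sqrt{D_b}$.

\textit{Summation.} Let $F_m=\sum_{b\subset B_m}D_b$, $X=x_2-x_1+1$ and $c_1=\min(1,2r)$. The $2X$ vertical boundary bonds of $B_m$ lie in $B_{m+1}$. Hence
\[
c_1F_m\leq T_m+C\sqrt{X(F_{m+1}-F_m)}.
\]
The sum $S=\sum_{m\geq0}e^{-m/M}F_m$ is finite, and $\sum_me^{-m/M}(F_{m+1}-F_m)\leq2S/M$. By the Cauchy--Schwarz inequality,
\[
c_1S\leq\sum_me^{-m/M}T_m+C\sqrt{XS}\leq\sum_me^{-m/M}T_m+\frac{c_1}2S+CX.
\]
Since $F_m$ is nondecreasing, $S\geq e^{-1}MF_M$, and the lemma follows.
\end{proof}

For fixed $\theta$ we have $|T_m|\leq C_\theta(m+1)$. Taking $x_2=-x_1=\lceil N^2\rceil$ and $M=\lceil N\rceil$ proves Proposition \ref{prop:entropy}. \qed

\subsection{Local equilibrium}

For a finite connected set $K$, let $\Sigma(K)=\sum_{b\subset K}\sqrt{D_b}$. The exchange of two sites of $K$ is a product of exchanges across bonds of $K$, each used at most twice. By \eqref{hellinger} and the triangle inequality, it changes $\mu$ by at most $C\Sigma(K)$ in total variation. In particular, the numbers $\mu(\eta(z)\eta(z'))$, for $z\neq z'$ in $K$, differ from one another by at most $C\Sigma(K)$.

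Let $K_1,K_2\subset K$ have $\ell$ sites each, and let $\bar\eta_{K_1},\bar\eta_{K_2}$ be the corresponding empirical densities. Expanding the square, we get
\be\label{two_sets}
\mu\big[(\bar\eta_{K_1}-\bar\eta_{K_2})^2\big]\leq C\big(\ell^{-1}+\Sigma(K)\big).
\ee
Let $\Av_N$ denote the average over $z\in Q_N$. By Proposition \ref{prop:entropy}, the average of $\sqrt{D_b}$ over $Q_N$ is at most $C/N$. So for $\ell\leq N$ and $z'\in\Z^2$ with $|z'|\leq N$,
\be\label{two_block}
\Av_N\,\mu\big[(\bar\eta_\ell(z)-\bar\eta_\ell(z+z'))^2\big]\leq C\Big(\frac1\ell+\frac{\ell+|z'|}N\Big).
\ee

For rational $k\in[0,1]$, fix an invariant coupling $\lambda_k$ of $\mu$ and $\nu_k$. Any limit point of $\Av_N\tau_z\lambda_k$ is invariant and translation invariant, so it is supported on ordered pairs. Its first marginal is exchangeable by \eqref{hellinger}, hence a mixture of Bernoulli measures. Its second marginal is $\nu_k$. Since $s(1-s)-k(1-k)=(1-k-s)(s-k)$, the law of large numbers shows that
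\be\label{one_block}
\Av_N\,\lambda_k\Big[\big|\bar g^\pm_\ell-(\bar\eta_\ell-k)^\pm\big|(z)+\big|\bar j^\pm_\ell-(1-k-\bar\eta_\ell)(\bar\eta_\ell-k)^\pm\big|(z)\Big]
\ee
tends to $0$ as $N\to\infty$ and then $\ell\to\infty$. By a diagonal argument, we choose $\ell_n\to\infty$, $\ell_n\leq n$, so slowly that for each rational $k$, \eqref{one_block} with $\ell=\ell_n$ tends to $0$ uniformly in $N\geq e^n$. From now on $\ell=\ell_n$, and $o(1)$ refers to $n\to\infty$, uniformly in $N\geq e^n$.

\subsection{Proof of Proposition \ref{prop:limit}}

\textit{Horizontal regularity.} Fix a rational $k$, numbers $\varepsilon,\delta\in(0,1)$ and $A\geq1$, and a smooth compactly supported $\varphi\geq0$ on $\R$. Constants may depend on $A$ and $\varphi$. Let $\varpi$ be a probability vector supported in $[-\delta N,\delta N]\cap\Z$, whose discrete derivatives of order $i\leq2$ are $O((\delta N)^{-1-i})$. For a lane $y_0$, set
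\[
G^\pm(x)=\sum_y\varpi(y)\,g^\pm(x,y_0+y),
\]
and define $J^\pm$ and $K^\pm$ in the same way from $j^\pm$ and $\kappa^\pm$. By \eqref{balance},
\be\label{smeared}
\widetilde\Gen G^\pm(x)=J^\pm(x-1)-J^\pm(x)-K^\pm(x)+O((\delta N)^{-2}).
\ee
By invariance, the sum of $\lambda_k(K^\pm(x))$ over any interval of length $O(N^2)$ is $O(\delta^{-2})$.

Let $R=\lfloor\varepsilon N^2\rfloor$. Define $\mathsf s(h)=1-h/R$ for $0<h\leq R$, $\mathsf s(h)=-1-h/R$ for $-R\leq h\leq0$, and $\mathsf s(h)=0$ otherwise. Then
\[
\mathsf s(h+1)-\mathsf s(h)=2\cdot\mathbf 1_{\{h=0\}}-R^{-1}\mathbf 1_{\{-R\leq h<R\}}.
\]
Consider the interaction functional
\[
I=N^{-2}\sum_{x,h}\varphi(x/N^2)\,\mathsf s(h)\,G^+(x)G^-(x+h).
\]
Applying \eqref{smeared} to each factor and summing by parts, we obtain
\begin{align*}
\widetilde\Gen I=\mathcal E+N^{-2}\sum_x\varphi(x/N^2)\Big\{&2\big[G^+(x)J^-(x)-J^+(x)G^-(x+1)\big]\\
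&+\frac1R\sum_{|h|\leq R}\big[J^+(x)G^-(x+h)-G^+(x)J^-(x+h)\big]\Big\},
\end{align*}
where $\lambda_k|\mathcal E|\leq C\varepsilon\delta^{-2}+o(1)$. Indeed, the last two terms of \eqref{smeared} contribute $O(\varepsilon\delta^{-2})$, and the gradient of $\varphi$ contributes $O(\varepsilon)$. Simultaneous jumps of the two factors require $|h|\leq1$ and contribute $O(\sum_y\varpi(y)^2)=o(1)$.

Average over $|y_0|\leq AN$, and write $s_x=\bar\eta_\ell(x,y_0)$. By \eqref{one_block} and \eqref{two_block}, we may replace $G^\pm(x)$ by $(s_x-k)^\pm$, $J^\pm(x)$ by $(1-k-s_x)(s_x-k)^\pm$, and $s_{x+1}$ by $s_x$ in the first bracket. The mean error is at most $C\sqrt\delta+o(1)$. The first bracket then vanishes, and the second becomes $-\Phi_k(s_x,s_{x+h})$, where
\[
\Phi_k(s,s')=(s-k)^+(k-s')^+(s-s')\geq0.
\]
Since $\lambda_k(\widetilde\Gen I)=0$, letting $n\to\infty$, $\varepsilon\to0$ and $\delta\to0$ in this order yields
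\[
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1\varepsilon\int_{-\varepsilon}^\varepsilon\!dh\int_{|y|\leq A}\varphi(x)\,\Exp\,\Phi_k\big(u_n(0,x,y),u_n(0,x+h,y)\big)\,dx\,dy=0.
\]
For each $\beta>0$, the sum of $\Phi_k(s,s')$ over a suitable finite set of rationals $k$ is bounded below on $\{s-s'\geq\beta\}$. Exchanging the two points treats $\{s'-s\geq\beta\}$. So the last display also holds with $\Phi_k(s,s')$ replaced by $|s-s'|$.

\medskip\noindent
\textit{Tightness.} Together with \eqref{two_block}, this shows that on compact sets $u_n$ is close in mean to its mollification in $(x,y)$, uniformly for large $n$. Let $\phi(x,y)$ be smooth with compact support. The generator applied to $N^{-3}\sum_z\phi(x/N^2,y/N)\eta(z)$ is $O(N^{-2})$, and the associated martingale has variance $O(1/N)$ over times of order $N^2$. Therefore
\[
\Exp\Big|\int[u_n(t+s,\cdot)-u_n(t,\cdot)]\,\phi\Big|\leq C_\phi|s|+o(1).
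\]
So $u_n$ is also close in mean to its mollification in all three variables. For a fixed mollifier, mollified $[0,1]$-valued functions form a relatively compact set. This proves tightness.

\medskip\noindent
\textit{Proof of (i).} Run the coupled process from $\lambda_k$. For a smooth compactly supported $\phi\geq0$ on $\R^3$, apply Dynkin's formula to $N^{-3}\sum_z\phi(t,x/N^2,y/N)\,g^\pm_{N^2t}(z)$. The martingale has variance $O(1/N)$. Use \eqref{balance}, drop $\kappa^\pm\geq0$, and apply \eqref{one_block}. We find that the negative part of
\[
\int(u_n-k)^\pm\big[\partial_t\phi+(1-k-u_n)\partial_x\phi+r\,\partial_y^2\phi\big]
\]
tends to $0$ in mean. This gives \eqref{kruzhkov} for rational $k$, and for all $k$ by continuity.

\medskip\noindent
\textit{Proof of (ii).} The law of $u$ is invariant under time shifts. It is also invariant under the scalings $(t,x,y)\mapsto(\sigma^2t,\sigma^2x,\sigma y)$. Indeed, such a scaling replaces $N$ by $\sigma N$, which changes the law of $N$ by at most $|\log\sigma|/n$ in total variation. It remains to apply the following lemma to $U(t,x,y)=1-2u(t,x,\sqrt r\,y)$, with $c=1-2k$.

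\begin{lemma}\label{lem:liouville}
Let $U:\R^3\to[-1,1]$ be a random function whose law is invariant under time shifts and under the above scalings. Suppose that almost surely, for all $c\in[-1,1]$,
\[
m_c^\pm:=\partial_y^2(U-c)^\pm-\partial_t(U-c)^\pm-\partial_x\Big[\frac{U+c}2(U-c)^\pm\Big]\geq0.
\]
Then $U$ is almost surely constant on each of the sets $\{x<0\}$ and $\{x>0\}$.
\end{lemma}

\begin{proof}
\textit{(a) For $c>0$, $m_c^+$ vanishes on $\{x<0\}$.} On this set, $P_c=\Prob(U>c)$ is a function of $\zeta=y/\sqrt{-x}$ only. So are
\[
W_c=\Exp(U-c)^+=\int_c^1P_{c'}\,dc',\qquad F_c=\Exp\Big[\frac{U+c}2(U-c)^+\Big]=\int_c^1c'P_{c'}\,dc'.
\]
Thus $\Exp m_c^+=|x|^{-1}M_c$, where $M_c=W_c''-\frac\zeta2F_c'$ is a nonnegative measure in the variable $\zeta$. It satisfies
\be\label{weak_M}
\int\psi\,dM_c=\int\Big[W_c\,\psi''+\tfrac12F_c\,(\zeta\psi)'\Big]d\zeta
\ee
for test functions $\psi$ and, by truncation, for products of polynomials and Gaussians.

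Let $\Gamma_c(\zeta)=e^{-c\zeta^2/4}$ and $E(c)=\int\Gamma_c\,dM_c$. By \eqref{weak_M}, $E$ is locally Lipschitz on $(0,1]$, and $E(1)=0$. We have $\partial_cW_c=-P_c$, $\partial_cF_c=-cP_c$ and $\Gamma_c''+\frac c2(\zeta\Gamma_c)'=0$. So only the derivative of $\Gamma_c$ contributes to that of $E$:
\[
E'(c)=-\frac14\int\zeta^2\,\Gamma_c\,dM_c\qquad\mbox{for a.e. }c.
\]
Fix $c_*>0$. By \eqref{weak_M}, $\int\zeta^2e^{-c_*\zeta^2/8}dM_c$ is bounded in $c$. Splitting the integral at $|\zeta|=R$ gives $|E'(c)|\leq R^2E(c)+Ce^{-c_*R^2/8}$ for $c\geq c_*$ and all $R$. Optimizing in $R$, we get
\[
|E'|\leq CE\log(2+1/E)\qquad\mbox{a.e. on }[c_*,1].
\]
Osgood's uniqueness criterion gives $E\equiv0$. Hence almost surely $m_c^+=0$ on $\{x<0\}$ for all rational $c>0$, and by continuity for all $c>0$.

\textit{(b) $U^+$ is constant on $\{x<0\}$.} Differentiating in $c$, we see that for a.e.\ $c\in(0,1)$ the function $\chi_c=\mathbf 1_{\{U>c\}}$ solves
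\[
\partial_t\chi_c+c\,\partial_x\chi_c=\partial_y^2\chi_c\qquad\mbox{on }\{x<0\}.
\]
Call such $c$ good. For a.e.\ fixed value of $s=t-x/c$, this is a heat equation in $(x,y)$. Its solutions are smooth, and $\chi_c$ takes only the values $0$ and $1$. So $\chi_c$ is a function of $s$ alone.

Let $c'<c$ be good. The map $(t,x)\mapsto(t-x/c,\,t-x/c')$ sends $\{x<0\}$ onto $\{s<s'\}$. Since $\chi_c\leq\chi_{c'}$, we get
\be\label{overtake}
\chi_c(s)\leq\chi_{c'}(s')\qquad\mbox{for a.e. }s<s'.
\ee
Let $\alpha$ be the essential supremum of $U^+$ on $\{x<0\}$, and let $c<\alpha$ be good. Apply Poincar\'e recurrence to rational levels and bounded sets of $(x,y)$. It shows that, almost surely, $\{\chi_c=1\}$ meets every half-line $(-\infty,-T)$ in a set of positive measure. By \eqref{overtake}, $\chi_{c'}\equiv1$ for all good $c'<c$. Thus $U^+=\alpha$ on $\{x<0\}$.

\textit{(c) Conclusion.} The hypotheses are preserved by $U\mapsto-U(t,-x,y)$. So $U^-$ equals a constant $\beta$ on $\{x>0\}$, and it suffices to prove that $U$ is constant there. This is clear if $\beta>0$. Assume $\beta=0$, so that $U\geq0$ on $\{x>0\}$.

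We use the following observation. Let $w$ and $F$ be bounded, vanish on $\{x<0\}$, and satisfy $F\geq c\,w\geq0$ for some $c>0$ and $\partial_tw+\partial_xF\leq\partial_y^2w$. Then $w=0$. Indeed, $Z(x)=\int Fe^{-\sqrt{1+t^2}-\sqrt{1+y^2}}\,dt\,dy$ satisfies $Z'\leq(C/c)Z$ and vanishes for $x<0$.

Taking $w=(U-c)^+$ with $c>\alpha$ gives $U\leq\alpha$ everywhere. If $\alpha=0$, then $U=0$ on $\{x>0\}$. If $\alpha>0$, then $U=\alpha$ on $\{x<0\}$ and $U\geq0$ everywhere. The observation applies to $w=(U-\alpha)^-$, whose flux is at least $\alpha w/2$, and gives $U\equiv\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gain}}

We work along a subsequence on which $u_n$ converges in law to $u$. Let $u_+$ be the random value of $u$ on $\{x>0\}$.

\medskip\noindent
\textit{Boundary laws.} In the setting of Lemma \ref{lem:box}, suppose $x_2-x_1\geq\ell$. Let $b=b^\pm$ be a horizontal boundary bond of $B_m$ in lane $y$. Let $z'$ be its outer endpoint, and $\omega$ the configuration outside $B_m\cup b$. Let $K_1$ consist of the $\ell$ sites of $B_m$ in lane $y$ that are closest to $b$. Let $K$ be the ball of radius $2\ell$ around $z'$.

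Exchanges within $K_1\cup b$ do not affect $\omega$. So $\pi_m^\pm(y)$ is within $C\Sigma(K)$, in $L^1(\mu)$, of the conditional law given $\omega$ of any pair of distinct sites of $K_1$. Averaging over pairs, it is within $C(\Sigma(K)+1/\ell)$ of $\mu[\nu_{\bar\eta_{K_1}}\mid\omega]$. Now $\bar\eta_\ell(z')$ is a function of $\omega$. By \eqref{two_sets},
\be\label{boundary_law}
\mu\big\|\pi_m^\pm(y)-\nu_{\bar\eta_\ell(z')}\big\|\leq C\big(\Sigma(K)+1/\ell\big)^{1/2}.
\ee
The right-hand side does not depend on $m$, and its average over $z'\in Q_{AN}$ is $o(1)$ for every $A$. The same bound holds for the difference between $\mu(\bar\eta_\ell(z'))$ and the density at the inner endpoint of $b$.

\medskip\noindent
\textit{Cancellation of fluxes.} Fix $\varepsilon\in(0,1)$ and $1\leq A\leq A'$. Apply Lemma \ref{lem:box} with $M=\lceil A'N\rceil$. Choose the integer $x_1$ uniformly in $[\varepsilon N^2/2,\varepsilon N^2]$ and the integer $x_2$ uniformly in $[A^2N^2,2A^2N^2]$. Take expectations over $N$, $x_1$ and $x_2$.

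By \eqref{boundary_law}, the terms of $T_m$ can be replaced by continuous functions of $\bar\eta_\ell$ on the two sides of the box. By stationarity in time and the convergence of $u_n$, on both sides we can then replace $\bar\eta_\ell$ by $u_+$. Values $m\gg M$ are controlled by $|T_m|\leq C_\theta(m+1)$. The density terms cancel, and we obtain
\[
\lim_n\Exp\Big[\frac1{NM}\sum_me^{-m/M}T_m\Big]=-2A'\,\Exp\big[\psi_\theta^-(\nu_{u_+})+\psi_\theta^+(\nu_{u_+})\big].
\]
By \eqref{cancel}, this tends to $0$ as $\theta\downarrow0$. So Lemma \ref{lem:box} gives
\[
\limsup_n\Exp\Big[N^{-1}\sum_{b\subset Q_{AN}\cap\{x\geq\varepsilon N^2\}}D_b\Big]\leq CA^2/A'.
\]
Letting $A'\to\infty$ shows that the left-hand side is zero. The region $\{x\leq-\varepsilon N^2\}$ is treated in the same way.

\medskip\noindent
\textit{Conclusion.} By the Cauchy--Schwarz inequality, these two regions contribute $o(1)$ to $\Exp[N^{-2}\sum_{b\subset Q_{AN}}\sqrt{D_b}]$. The remaining strip contains $O(\varepsilon AN^3)$ bonds, so by Proposition \ref{prop:entropy} it contributes at most $CA\sqrt\varepsilon$. Since $\varepsilon$ is arbitrary, this expectation tends to $0$ for every $A$.

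Finally, $\sum_{b\subset Q_{AN}}\sqrt{D_b}\leq CA^2N^2$ for all $A\geq1$, and $\phi_N\leq e^{-A}$ outside $Q_{AN}$. By dominated convergence, $\Exp[N^{-2}\sum_b\phi_N(b)\sqrt{D_b}]\to0$. As $N\geq e^n$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:birkhoff}}

The distance $d_N(\eta,\xi)=\sum_z\phi_N(z)|\eta(z)-\xi(z)|$ metrizes the product topology. Let $W_N(\mu,\mu')$ be the minimum of its mean over couplings of $\mu$ and $\mu'$.

\begin{lemma}\label{lem:transport}
For every $z\in\Z^2$, $W_N(\mu,\tau_z\mu)\leq C_z\sum_b\phi_N(b)\sqrt{D_b}$.
\end{lemma}

\begin{proof}
A unit translation changes $\phi_N$ by a bounded factor. By the triangle inequality, it suffices to treat $z=-e_1$ and $z=-e_2$. The two cases are the same, and we treat the first.

Fix $R$. For $-R\leq i\leq R$, let $\Theta_i$ be the permutation of a given lane that moves the content of site $i$ to site $-R$, and shifts the contents of $-R,\dots,i-1$ one step to the right. Then $\Theta_{-R}$ is the identity, and $\Theta_{i+1}$ is the exchange across $b=\{i,i+1\}$ followed by $\Theta_i$.

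The measures $\mu$ and $\mu^b$ agree off $b$. By \eqref{hellinger}, they have a coupling in which the configurations differ only on $b$, and do so with probability at most $\sqrt{2D_b}$. The map $\Theta_i$ sends the two discrepancies to the sites $-R$ and $i+1$, where the weight is at most $\phi_N(b)$. Hence
\[
W_N(\Theta_i\mu,\Theta_{i+1}\mu)\leq2\phi_N(b)\sqrt{2D_b}.
\]
This bound is unchanged if the same permutation of the other lanes is applied to both measures. Sum over $i$, and successively over the lanes $|y|\leq R$. As $R\to\infty$, the resulting permutation converges pointwise to $\tau_{-e_1}$.
\end{proof}

Let $\mu\in\I_e$ and $z\in\Z^2$. By Proposition \ref{prop:gain} and Lemma \ref{lem:transport}, along a sequence $N\to\infty$ there are couplings of $\mu$ and $\tau_z\mu$ under which $d_N$ has mean $o(N^2)$. Run the coupled process from such a coupling.

We have $|\phi_N(\cdot+e_1)-\phi_N|\leq CN^{-2}\phi_N$ and $\Delta\phi_N\leq CN^{-2}\phi_N$. So \eqref{balance} gives
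\[
\frac d{dt}\Exp\,d_N(\eta_t,\xi_t)\leq CN^{-2}\,\Exp\,d_N(\eta_t,\xi_t)-\sum_{z'}\phi_N(z')\,\Exp\,\kappa_t^+(z').
\]
By Gronwall's lemma, for every site $z'$,
\[
\frac{\phi_N(z')}{N^2}\int_0^{N^2}\Exp\,\kappa_t^+(z')\,dt\leq CN^{-2}\,\Exp\,d_N(\eta_0,\xi_0)\longrightarrow0.
\]
A limit point of the time averages over $[0,N^2]$ is thus an invariant coupling of $\mu$ and $\tau_z\mu$ under which $\kappa^+$ vanishes. By Lemma \ref{lem:order}, $\mu$ and $\tau_z\mu$ are ordered. \qed

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

The idea is that a flat interface normal to $e_1$ carries a current in the direction $e_2$, which is a periodic function of its position. A step of height one in the interface is then itself a shock. In high dimension this step does not spread.

Write $z=(x_1,x_2,y)$ with $y\in\Z^{d-2}$. Let $\gamma=\log(p_1/q_1)$ and $\alpha(s)=1/(1+e^{-\gamma s})$. For $s\in\R$, the product measure $\beta_s$ with density $\alpha(x_1+s)$ at $z$ is invariant \cite[Theorem 2]{bl}. For a measure $\mu$, let
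\[
\mathcal J(\mu,x_2)=\sum_{x_1\in\Z}\mu\big[p_2\,\eta(z)(1-\eta(z+e_2))-q_2\,\eta(z+e_2)(1-\eta(z))\big],\qquad z=(x_1,x_2,0).
\]
Under $\beta_s$, this current equals $J(s)=(p_2-q_2)\sum_{x\in\Z}[\alpha(1-\alpha)](x+s)$. The function $\alpha(1-\alpha)(s)=\frac14\cosh^{-2}(\gamma s/2)$ has a strictly positive Fourier transform. By Poisson summation,
\be\label{periodic_current}
J(0)>J(1/2).
\ee

Let $\mu_0$ be the product measure that agrees with $\beta_{-1/2}$ on $\{x_2\leq0\}$ and with $\beta_{1/2}$ on $\{x_2\geq1\}$. Let $\mu_t=\mu_0S_t$, and let $\mu\in\I$ be a limit point of $t^{-1}\int_0^t\mu_s\,ds$. All these measures are invariant under translations in $y$. By attractiveness they lie between $\beta_{-1/2}$ and $\beta_{1/2}$. In particular, under each of them,
\be\label{tails}
\Prob(\eta(z)=1)\leq Ce^{\gamma x_1},\qquad\Prob(\eta(z)=0)\leq Ce^{-\gamma x_1}.
\ee

\medskip\noindent
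\textit{Step one: $\mu\neq\beta_0$.} By \eqref{tails}, the sums over $x_1$ below converge uniformly. Conservation of particles gives
\[
0\leq\sum_{x_2=1}^R\sum_{x_1}\big[\alpha(x_1+\tfrac12)-\rho_{\mu_t}(x_1,x_2,0)\big]=\int_0^t\big[\mathcal J(\mu_s,R)-\mathcal J(\mu_s,0)\big]ds.
\]
As $R\to\infty$, $\mathcal J(\mu_s,R)\to J(1/2)$ by the Feller property. Hence $\mathcal J(\mu,0)\leq J(1/2)$, and \eqref{periodic_current} shows that $\mu\neq\beta_0$.

\medskip\noindent
\textit{Step two: concentration.} For a finite set $B\subset\Z^{d-2}$, let
\[
F_B(\eta)=\frac1{2|B|}\sum_{y\in B}[\eta(0,0,y)+\eta(0,1,y)].
\]
We claim that
\be\label{concentration}
\mu\big[(F_B-\tfrac12)^2\big]\to0\qquad\mbox{as }|B|\to\infty.
\ee
The map $\eta\mapsto1-\eta(-x_1,1-x_2,y)$ preserves the dynamics and $\mu_0$, and it sends $F_B$ to $1-F_B$. So $\mu_t(F_B)=1/2$ for all $t$, and it suffices to bound the variance of $F_B$ under $\mu_t$ uniformly in $t$.

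Let $\delta_s(z)$ be the largest change of $S_sF_B$ caused by flipping the site $z$. Under the basic coupling, such a flip creates a single discrepancy. Whatever the configuration, its $y$-coordinate moves as a simple random walk $Y$ with rate $r$ to each neighbour. Its $x_2$-coordinate changes only when a clock rings on one of the two adjacent bonds parallel to $e_2$. The number $\mathsf N$ of these rings is a Poisson process independent of $Y$, since all the intensities are constant and no two jumps are simultaneous. Thus
\[
\delta_s(z)\leq h_s(y)\,\Prob(\mathsf N_s\geq|x_2|-1),\qquad h_s(y)=|B|^{-1}\Prob(y+Y_s\in B).
\]
We have $\sum_yh_s(y)=1$ and $h_s\leq\min\{|B|^{-1},C(1+s)^{-(d-2)/2}\}$. Therefore
\[
V_s:=\sum_ze^{-\gamma|x_1|}\delta_s(z)^2\leq C(1+s)\min\big\{|B|^{-1},(1+s)^{-(d-2)/2}\big\}.
\]
The standard variance decomposition reads
\[
\operatorname{Var}_{\mu_t}F_B=\operatorname{Var}_{\mu_0}(S_tF_B)+\int_0^t\mu_{t-s}\Big[\sum_{z,z'}p(z'-z)\eta(z)(1-\eta(z'))\big(S_sF_B(\eta^{z,z'})-S_sF_B(\eta)\big)^2\Big]ds.
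\]
Apply the Efron--Stein inequality to the first term, and \eqref{tails} to both. This gives
\[
\operatorname{Var}_{\mu_t}F_B\leq CV_t+C\int_0^\infty V_s\,ds.
\]
For $d\geq7$, the function $(1+s)^{1-(d-2)/2}$ is integrable. So the right-hand side tends to $0$ as $|B|\to\infty$, uniformly in $t$. This proves \eqref{concentration}.

\medskip\noindent
\textit{Step three: $\tau_{e_2}\mu\neq\mu$.} Suppose the contrary. Time averages of the coupled process started from $\mu\otimes\beta_0$ give an invariant coupling $\lambda$ of $\mu$ and $\beta_0$ that is invariant under translations by $e_2,\dots,e_d$. By \eqref{tails}, its discrepancy density is summable in $x_1$.

Write the balance of discrepancies at a site as in \eqref{balance}, now with a current in each direction, and sum over $x_1$. The currents cancel, so the annihilation term has mean zero. As in Lemma \ref{lem:order}\textit{(i)}, $\lambda$ is supported on ordered pairs. Consequently,
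\[
\lambda(\eta(0)\neq\xi(0))=\lambda|F_B(\eta)-F_B(\xi)|.
\]
The right-hand side tends to $0$ as $|B|\to\infty$, by \eqref{concentration} and the law of large numbers for $\beta_0$. So there is almost surely no discrepancy at the origin. Any discrepancy can be brought to the origin by finitely many clock rings, so by invariance there is none at all. Thus $\mu=\beta_0$, which contradicts step one.

\medskip\noindent
\textit{Final step.} By Choquet's theorem, $\mu$ is a mixture of measures $\mu'\in\I_e$. For an integer $m\geq1$, let $\mathcal C_m=\{z:x_1\geq|z|/m\}$. By \eqref{tails},
\be\label{cones}
\sum_{z\in\mathcal C_m}\big[1-\rho_{\mu'}(z)+\rho_{\mu'}(-z)\big]<\infty\qquad\mbox{for all }m
\ee
holds with $\mu$ in place of $\mu'$, and hence for almost every $\mu'$. By step three, we can choose $\mu'\in\I_e$ satisfying \eqref{cones} and $\tau_{e_2}\mu'\neq\mu'$.

Suppose $\mu'$ is $v$-homogeneous. Then $v$ is not parallel to $e_1$, so there is a vector $w\perp v$ with $w_1>0$. By Dirichlet's approximation theorem, there are $t_n\to\infty$ and $z_n\in\Z^d$ with $|z_n-t_nw|\to0$. The sites $z_n$ eventually lie in one cone $\mathcal C_m$, so $\rho_{\mu'}(z_n)\to1$ and $\rho_{\mu'}(-z_n)\to0$. But $\langle\pm z_n,v\rangle\to0$, so both sequences converge to $f_{\{0\}}(0)$. This is a contradiction. \qed

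\end{document}
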